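\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\area}{\mathrm{area}}
\newcommand{\dinv}{\mathrm{dinv}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\tie}{\mathrm{tie}}
\newcommand{\mon}{\mathrm{mon}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Doubly labelled polyominoes]{The $q,t$-Frobenius characteristic of doubly labelled parallelogram polyominoes}
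\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group $\Sy_k\times\Sy_n$ acts on the parallelogram polyominoes in which all $k$ east steps of the lower path and all $n$ north steps of the upper path are labelled. We compute the Frobenius characteristic of this action, refined by area and by a dinv statistic, in terms of a divided difference of Macdonald eigenoperators. The result is symmetric in $q$ and $t$, and under the exchange of the two paths. At $t=1/q$ it has a three-term closed form, which proves a formula observed by Aval, Bergeron and Garsia. We also show that it is Schur positive in both alphabets simultaneously, by constructing a bigraded module.
\end{abstract}

\maketitle
{\setcounter{tocdepth}{1}\footnotesize\tableofcontents}

\section{Introduction}
Aval, Bergeron and Garsia \cite{ABG} proved that the $\Sy_n$-module $\LL_{k,n}$ of parallelogram polyominoes of width $k$ and height $n$, labelled along the upper path, has Frobenius characteristic
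\begin{equation}\label{single}
\frac1k\binom{n+k-2}{k-1}h_n[k\z].
\end{equation}
They proposed $\omega\Delta_{h_{k-1}}(e_n)$ as its $q,t$-analog, and evaluated this at $t=1/q$. For the $\Sy_k\times \Sy_n$-module $\LL^{(2)}_{k,n}$, in which the lower path is labelled as well, they found experimentally the characteristic
\begin{equation}\label{double}
\frac{h_k[(n-1)\y]\,h_n[k\z]}{n-1}+\frac{h_k[n\y]\,h_n[(k-1)\z]}{k-1}
-\frac{(n+k-1)\,h_k[(n-1)\y]\,h_n[(k-1)\z]}{(n-1)(k-1)}.
\end{equation}
They also suggested an operator formula for one area-graded isotypic component, and asked for the others. (We refer throughout to the January 2013 version of \cite{ABG}.)

A dinv statistic for $\LL_{k,n}$ is now available, from the bijections in \cite{DIV} and the extended Delta theorem \cite{BHMPS}. At $t=1$, Iraci and Romero \cite{IR} interpret $\Delta_{m_\gamma}(e_n)$ by polyominoes. This accounts for the smaller module $\LL^{(2,\star)}_{k,n}$ of \cite{ABG}, where the label of the first east step is frozen. The elements of $\LL^{(2)}_{k,n}$ are counted in \cite{prime} as prime $(p,q)$-parking functions. Schur positivity of $\Delta_{s_\kappa}(e_n)$ was conjectured in \cite{BGHT}, and that of $\Delta_{s_\kappa}\nabla(e_n)$ was proved in \cite{Haiman}.

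We treat the full module $\LL^{(2)}_{k,n}$, with both parameters. To label the first east step, we replace $\Delta_f$ by a divided difference $\partial_f$. Theorem~\ref{main} gives a shuffle formula for the functions $\partial_{s_\lambda}(e_n)$, their symmetries, and a $q$-analog of \eqref{double}. It describes all the isotypic components, and \eqref{single} is one coefficient of it at $q=t=1$. It also shows that $\Delta_{s_\kappa}\partial_{s_\lambda}(e_n)$ is Schur positive for all $\kappa$ and $\lambda$. The polyominoes are the case $\kappa=\emptyset$, and the conjecture of \cite{BGHT} is the case $\lambda=(1)$.

The shuffle formula is proved in the Dyck path algebra \cite{CM,CGM}, by a sweep in the spirit of \cite{Mellit}. The module comes from Springer theory. Its construction is inspired by the geometric models for $\nabla$ in \cite{Hikita,CM2}.

\section{Doubly labelled polyominoes}
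Let the $i$th column of a parallelogram polyomino extend from height $b_i$ to height $a_i$, and put $a_0=0$. Set $r_i=a_i-a_{i-1}$ and $m_i=a_{i-1}-b_i-1$. The polyominoes of width $k$ and height $n\ge1$ then correspond to the integer sequences with
\[
m_1=-1,\qquad 0\le m_{i+1}\le m_i+r_i,\qquad r_i\ge0,\qquad r_1+\dots+r_k=n.
\]
The area, which is the number of boxes minus $k+n-1$, equals $m_2+\dots+m_k$. The north steps of the upper path are denoted $(i,h)$, with $1\le h\le r_i$.

We use positive integers as labels, with repetitions allowed. The lower east step of column $i$ has a label $\ell_i$, and these decrease weakly along consecutive east steps. The north step $u=(i,h)$ has a label $p(u)$, which increases strictly with $h$. We write $\y^\pi=\prod y_{\ell_i}$ and $\z^\pi=\prod z_{p(u)}$.

\subsection*{The dinv statistic}
Tuples are ordered lexicographically, and adding an integer to a tuple means adding it to the first entry. Call $\alpha_i=(m_i,\ell_i)$ the \emph{site} of column $i$, and put $\beta_i=\alpha_i+r_i$. Since $b_{i+1}-b_i=m_i+r_i-m_{i+1}$, the upper bound on $m_{i+1}$ and the condition on east labels together read
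\begin{equation}\label{adjacent}
\alpha_{i+1}\le\beta_i .
\end{equation}
For any integer $h$, define the \emph{rank} $\rho(i,h)=(m_i+h,\ell_i,-m_i,i)$. With $u,v$ running over north steps, set
\begin{align*}
\inv(\pi)&=\#\{(u,v):\rho(u)<\rho(v)<\rho(u)+1,\ p(u)<p(v)\},\\
\dinv(\pi)&=\inv(\pi)+\#\{i<j: r_j>0,\ \alpha_j\le\alpha_i\le\beta_j\}.
\end{align*}
Let
\[
\D_{k,n}=\sum_\pi q^{\dinv(\pi)}t^{\area(\pi)}\y^\pi\z^\pi ,
\]
and let $\D^{(s)}_{k,n}$ be the part of this sum with $\ell_1=s$. At $q=1$, each shape contributes a factor $h_a(\y)$ for each lower horizontal run of length $a$, and a factor $e_a(\z)$ for each upper vertical run of length $a$. Hence
\begin{equation}\label{qone}
\omega_\z\D_{k,n}\big|_{q=1}=\Frob(\LL^{(2)}_{k,n})(\y,\z;t),
\end{equation}
where $t$ marks the area. For example, the three shapes with $k=n=2$ contribute to $\D_{2,2}$ the terms $t\,h_2(\y)e_2(\z)$, $h_{11}(\y)e_2(\z)$ and $h_2(\y)(h_2(\z)+qe_2(\z))$.

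\subsection*{Sorting the columns}
A \emph{configuration} is a list of labelled columns as above, with $m_1=-1$ and the other $m_i\geq 0$, in which \eqref{adjacent} is replaced by $\alpha_1\le\dots\le\alpha_k$. Its area and inv are defined by the same formulas. A column is \emph{empty} if $r_i=0$. For a site $\sigma=(m,\ell)$ with $m\ge0$, and for $i\ge2$, set $x_\sigma=t^my_\ell$ and
\begin{align*}
k_\sigma&=\#\{j:\alpha_j=\sigma\},& c_\sigma&=\#\{j:\alpha_j<\sigma\le\beta_j\},\\
c_i&=\#\{j<i:\alpha_i\le\beta_j\},& \tie&=\#\{j<j':\alpha_j=\alpha_{j'},\ r_j>0\}.
\end{align*}
We write $[a]=(1-q^a)/(1-q)$ and
\[
W_{c,j}(x)=q^{\binom j2}\qbinom{c+j-1}{j}\frac{x^j}{(x;q)_{c+j}},
\]
with $W_{0,j}=\delta_{j,0}$ and $W_{c,-1}=0$.

\begin{lemma}\label{sort}
Summing over configurations $C$ with $n$ north steps and $\ell_1=s$, we have
\begin{align}
\sum_k\D^{(s)}_{k,n}&=y_s\sum_{C\text{ without empty columns}}q^{\inv}\,\z^C\prod_\sigma W_{c_\sigma,k_\sigma}(x_\sigma),\label{sortA}\\
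\D^{(s)}_{k,n}&=\sum_{C\text{ with $k$ columns}}q^{\inv+\tie}\,t^{\area}\,\y^C\z^C\,\frac{[c_2]\cdots[c_k]}{\prod_\sigma[k_\sigma]!}.\label{sortB}
\end{align}
\end{lemma}

\begin{proof}
We use the insertion argument familiar from parking functions \cite{Haglund}. Fix the first column. At each other site, fix the ordered list of nonempty labelled columns and the number of empty ones. These data determine inv, area and the monomial.

If $\sigma$ is the largest site used, deleting its columns preserves \eqref{adjacent}. Conversely, they may be put back precisely in blocks following columns with $\alpha_i<\sigma\le\beta_i$. Write $0$ for each of these $c=c_\sigma$ columns, $1$ for each of the $j$ nonempty columns at $\sigma$, and $2$ for each empty column at $\sigma$. The insertions correspond to the words in these letters that begin with $0$. Each increases $\dinv-\inv$ by $\binom j2$ plus the number of inversions of the word. So the sum of $q^{\dinv-\inv}$ over the polyominoes with the given data is the product over $\sigma$ of
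\[
q^{\binom j2}\qbinom{k_\sigma}{j}\qbinom{c+k_\sigma-1}{k_\sigma}.
\]
Multiplying by $x_\sigma^{k_\sigma}$ and summing over $k_\sigma\ge j$ gives $W_{c,j}(x_\sigma)$, whence \eqref{sortA}. For \eqref{sortB}, the first two factors enumerate by $\tie$ the shuffles of the empty and nonempty columns at $\sigma$, and the $c_i$ of these columns are $c,c+1,\dots,c+k_\sigma-1$.
\end{proof}

\section{Operators and Macdonald polynomials}
As in \cite{ABG}, $H_\mu$ is the modified Macdonald polynomial. The cell $(i,j)$ of $\mu$ has \emph{weight} $q^it^j$, where $i,j\ge0$. Let $B_\mu$ be the sum of the weights and $\overline B_\mu$ the sum of their inverses, so that $\Delta_fH_\mu=f[B_\mu]H_\mu$. Put $M=(1-q)(1-t)$, $\Omega=\sum_jh_j$, and
\[
\Pi_\mu=\prod_{(i,j)\neq(0,0)}(1-q^it^j),\qquad w_\mu=\prod(q^a-t^{l+1})(t^l-q^{a+1}),
\]
where the products are over the cells of $\mu$, with arm $a$ and leg $l$. The Pieri coefficients are defined by $e_1^\perp H_\mu=\sum_\nu c_{\mu\nu}H_\nu$ and $e_1H_\nu=\sum_\mu d_{\mu\nu}H_\mu$. Here $\mu/\nu$ is a single cell, whose weight we denote by $\xi_{\mu\nu}$.

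We need the following classical identities \cite{GT,GHT,Haglund}, in which $\lambda$ and $\mu$ are nonempty:
\begin{gather}
e_n\Big[\frac{\y\z}M\Big]=\sum_{\mu\vdash n}\frac{H_\mu(\y)H_\mu(\z)}{w_\mu},\qquad H_\mu[1]=1,\qquad
\Pi_\mu H_\lambda[MB_\mu]=\Pi_\lambda H_\mu[MB_\lambda],\label{cauchy}\\
e_n=\sum_{\mu\vdash n}\frac{MB_\mu\Pi_\mu}{w_\mu}H_\mu,\qquad
(-qt)^{1-n}h_n=\sum_{\mu\vdash n}\frac{M\overline B_\mu\Pi_\mu}{w_\mu}H_\mu,\label{en}\\
\frac{Mc_{\mu\nu}}{w_\mu}=\frac{d_{\mu\nu}}{w_\nu},\qquad
\sum_\nu c_{\mu\nu}=B_\mu,\qquad \sum_\nu c_{\mu\nu}\xi_{\mu\nu}^{-1}=\overline B_\mu,\label{pieri}\\
M\sum_\nu c_{\mu\nu}\xi_{\mu\nu}^{j-1}=\delta_{j,1}+qt\,h_j\Big[\frac{MB_\mu-1}{qt}\Big]\qquad(j\ge1).\label{moments}
\end{gather}
Moreover, the operators $D_j^*f=f[\z-M/(qtv)]\,\Omega[v\z]\big|_{v^j}$ satisfy \cite{GHT}
\begin{equation}\label{Dstar}
qt(1-D_0^*)H_\mu=M\overline B_\mu H_\mu,\qquad D_1^*H_\nu=\nabla^{-1}e_1\nabla H_\nu=\sum_\mu d_{\mu\nu}\xi_{\mu\nu}^{-1}H_\mu .
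\end{equation}

\subsection*{A divided difference}
For a symmetric function $f$, define a linear operator by
\begin{equation}\label{partial}
\partial_f(H_\mu)=\Big(\sum_\nu\frac{c_{\mu\nu}}{B_\mu}\cdot\frac{f[B_\mu]-f[B_\nu]}{B_\mu-B_\nu}\Big)H_\mu\qquad(\mu\ne\emptyset).
\end{equation}
Since $h_k[B_\mu]-h_k[B_\nu]=\xi_{\mu\nu}h_{k-1}[B_\mu]$, we have $\partial_{h_k}=\Delta_{h_{k-1}}$. If $\lambda$ has $n$ rows and $\mu\vdash n$, then $s_\lambda[B_\nu]=0$. So \eqref{en} and \eqref{pieri} give
\begin{equation}\label{fullrows}
\partial_{s_\lambda}(e_n)=\Delta_{s_\lambda}\big((-qt)^{1-n}h_n\big)\qquad\text{if $\lambda$ has $n$ rows.}
\end{equation}

\section{Formula for the $q,t$-Frobenius of the doubly labelled module}
For $k,n\ge1$, set
\[
\F_{k,n}(\y,\z;q,t)=\sum_{\lambda\vdash k}s_\lambda(\y)\;\omega\,\partial_{s_\lambda}(e_n(\z)).
\]

\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] We have $\omega_\z\F_{k,n}=\sum_\pi q^{\dinv(\pi)}t^{\area(\pi)}\y^\pi\z^\pi$, summed over the doubly labelled polyominoes of width $k$ and height $n$.
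\item[(b)] We have $\F_{k,n}(\y,\z;q,t)=\F_{k,n}(\y,\z;t,q)=\F_{n,k}(\z,\y;q,t)$.
\item[(c)] For $k,n\ge2$,
\begin{multline*}
q^{(k-1)(n-1)}\F_{k,n}(\y,\z;q,1/q)=
\frac{h_k\big[[n-1]\y\big]\,h_n\big[[k]\z\big]}{[n-1]}
+\frac{h_k\big[[n]\y\big]\,h_n\big[[k-1]\z\big]}{[k-1]}\\
-\frac{[n+k-1]}{[n-1][k-1]}\,h_k\big[[n-1]\y\big]\,h_n\big[[k-1]\z\big].
\end{multline*}
\item[(d)] $\F_{k,n}$ is the Frobenius characteristic of a bigraded $\Sy_k\times\Sy_n$-module. More generally, for all partitions $\kappa$ and $\lambda$, the Schur coefficients of $\Delta_{s_\kappa}\partial_{s_\lambda}(e_n)$ lie in $\mathbb N[q,t]$.
\end{enumerate}
\end{theorem}

Together with \eqref{qone} and \eqref{fullrows}, parts (a)--(c) answer the questions of \cite{ABG} on $\LL^{(2)}_{k,n}$.

\begin{corollary}
The area-graded characteristic $\Frob(\LL^{(2)}_{k,n})(\y,\z;q)$ equals $\F_{k,n}(\y,\z;q,1)$. At $q=1$ it is given by \eqref{double}, for $k,n\ge2$. The coefficient of $s_k(\y)$ in $\F_{k,n}$ is $\omega\Delta_{h_{k-1}}(e_n)$, and that of $s_{r^n}(\y)$ in $\F_{rn,n}$ is $\omega\nabla^r((-qt)^{1-n}h_n)$.
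\end{corollary}

For instance, writing the function of $\y$ first in each product,
\begin{align*}
\F_{2,2}&=(1+q+t)\,s_2s_2+s_2s_{11}+s_{11}s_2,\\
\F_{3,2}&=(1+q+t+q^2+qt+t^2)\,s_3s_2+(1+q+t)(s_3s_{11}+s_{21}s_2)+s_{21}s_{11}.
\end{align*}
We prove (b) and (c) now. Parts (a) and (d) are Propositions~\ref{shuffle} and~\ref{module}.

\begin{proof}[Proof of (b)]
Exchanging $q$ and $t$ amounts to conjugating the partitions in \eqref{en} and \eqref{partial}, which gives the first equality. For the second, note that $\F_{1,n}=h_1(\y)h_n(\z)$ and $\F_{n,1}=h_n(\y)h_1(\z)$. So let $k,n\ge2$. It suffices to prove the symmetry for
\[
K_{k,n}=\omega_\y\omega_\z\F_{k,n}=\sum_{\mu\vdash n}\sum_\nu\frac{M\Pi_\mu c_{\mu\nu}}{w_\mu\,\xi_{\mu\nu}}\big(e_k[\y B_\mu]-e_k[\y B_\nu]\big)H_\mu(\z).
\]
By \eqref{cauchy}, for $a,b\ge1$ the function
\[
J_{a,b}=\sum_{\mu\vdash b}\frac{\Pi_\mu}{w_\mu}e_a[\y B_\mu]H_\mu(\z)
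=\sum_{\lambda\vdash a,\ \mu\vdash b}\frac{\Pi_\mu H_\lambda[MB_\mu]}{w_\lambda w_\mu}H_\lambda(\y)H_\mu(\z)
\]
satisfies $J_{a,b}(\y,\z)=J_{b,a}(\z,\y)$. Put $P=qt(1-D_0^*)$ and $Q=D_1^*-e_1$. The symmetry will follow from
\begin{equation}\label{twoways}
K_{k,n}=P_\z J_{k,n}-Q_\z J_{k,n-1}\qquad\text{and}\qquad K_{k,n}=P_\y J_{k,n}-Q_\y J_{k-1,n}.
\end{equation}
The first identity follows from \eqref{pieri}, \eqref{Dstar} and $\Pi_\mu=(1-\xi_{\mu\nu})\Pi_\nu$. For the second, let $\Phi_\mu=\Omega[-\y B_\mu]=\sum_k(-1)^ke_k[\y B_\mu]$. The definition of $D_j^*$ and \eqref{moments} give
\[
(P_\y+Q_\y)\Phi_\mu=-\Phi_\mu\Big(h_1(\y)+qt\sum_{j\ge1}h_j(\y)\,h_j\Big[\frac{MB_\mu-1}{qt}\Big]\Big)
=M\sum_\nu\frac{c_{\mu\nu}}{\xi_{\mu\nu}}(\Phi_\mu-\Phi_\nu),
\]
because $\Phi_\nu=\Phi_\mu\,\Omega[\xi_{\mu\nu}\y]$. Taking the degree $k$ part proves \eqref{twoways}.
\end{proof}

\begin{proof}[Proof of (c)]
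We follow the hook calculation of \cite{ABG}. At $t=1/q$, each $H_\mu$ is a nonzero multiple of $s_\mu[\z/(1-q)]$, so $c_{\mu\nu}$ has no pole. Also $w_\mu\neq0$, and $\Pi_\mu=0$ unless $\mu=(n-r,1^r)$ is a hook. Let $\varepsilon_r$ be the term of this hook in the expansion \eqref{en} of $e_n$, and put $s=n-1-r$. The dual Cauchy identity gives
\[
e_n\big[[j]\z\big]=\sum_r(1-q^j)(-q^j)^{s}\,s_{(n-r,1^r)}\Big[\frac\z{1-q}\Big].
\]
Comparing with the case $j=1$, we get
\begin{equation}\label{hooks}
\sum_rq^{s(j-1)}\varepsilon_r=e_n\big[[j]\z\big]/[j].
\end{equation}
We have $B_\mu=q^{-r}[n]$. Removing the end of the arm gives $B_\nu=q^{-r}[n-1]$, and removing the end of the leg gives $B_\nu=q^{1-r}[n-1]$. The two sums in \eqref{pieri} determine the corresponding values of $c_{\mu\nu}/\xi_{\mu\nu}$, namely
\[
[n]\frac{1-q^{-s}}{q^{n-1}-1}\qquad\text{and}\qquad[n]\frac{q^r-1}{q^{n-1}-1}.
\]
These vanish when the arm or the leg, respectively, is absent. Hence $q^{(k-1)(n-1)}\sum_\lambda s_\lambda(\y)\partial_{s_\lambda}$ multiplies $\varepsilon_r$ by
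\[
q^{s(k-2)}h_k\big[[n]\y\big]+\frac{[k]\,q^{s(k-1)}-[n+k-1]\,q^{s(k-2)}}{[n-1]}\,h_k\big[[n-1]\y\big].
\]
Now use \eqref{hooks} with $j=k$ and $j=k-1$, and apply $\omega$.
\end{proof}

\section{The shuffle formula}
Take a finite alphabet $\y=y_1,\dots,y_L$, and split it as $\y'=y_1,\dots,y_{L'}$ and $\y''=y_{L'+1},\dots,y_L$. Theorem~\ref{main}(a) is the case $L'=0$ of the following.

\begin{proposition}\label{shuffle}
We have
\[
\sum_{s>L'}\D^{(s)}_{k,n}=\sum_{|\kappa|+|\lambda|=k}s_\kappa(\y')\,s_\lambda(\y'')\,\Delta_{s_\kappa}\partial_{s_\lambda}(e_n(\z)).
\]
\end{proposition}

\subsection*{The Dyck path algebra}
Let $V_c=\Lambda[u_1,\dots,u_c]$, where $\Lambda$ is the ring of symmetric functions in $\z$ over $\Q(q,t)$. We use the operators $d_\pm:V_c\to V_{c\pm1}$ and $T_i,\xi_i:V_c\to V_c$ of \cite{CM,CGM}, where $u_i$ and $\xi_i$ are called $y_i$ and $z_i$. On $V_c$ with $c\ge1$, put $\varphi=(d_-d_+-d_+d_-)/(q-1)$; our sign is opposite to that of \cite{CGM}. We rely on three known facts.

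\smallskip
(A) \cite[Section 3]{CGM}. The operator $T_i$ is linear over the polynomials symmetric in $u_i,u_{i+1}$, with $T_i1=1$ and $T_iu_{i+1}=qu_i$. On $V_0$, $d_-d_+$ is multiplication by $e_1$. On $V_c$,
\begin{gather*}
d_+F=T_1\cdots T_c\,F[\z+(q-1)u_{c+1}],\qquad \varphi=-T_1\cdots T_{c-1}u_c,\\
\xi_1d_+F=q^c\,F[\z+(q-1)tu_1](u_2,\dots,u_{c+1}),\\
d_-T_i=T_id_-\quad(i\le c-2),\qquad q\varphi d_-=d_-\varphi T_{c-1}\quad(c\ge2),
\end{gather*}
and the relation $\xi_1(qd_+d_--d_-d_+)=qt(d_+d_--d_-d_+)\xi_c$ holds. We write the latter as
\begin{equation}\label{cross}
\xi_1\varphi=t\varphi\xi_c+q^{-1}d_-\xi_1d_+ .
\end{equation}

(B) \cite{CGM}; see also \cite{GGS}. The space $V_c$ has a basis indexed by partitions $\mu$ with $c$ cells marked $1,\dots,c$, which form a horizontal strip and are removable in this order. For $c=0$ the basis is $\{H_\mu\}$. The operator $\xi_i$ multiplies by the weight of the cell marked $i$. Up to a nonzero scalar, $d_-$ erases the mark $c$. The operator $d_+$ gives a linear combination of the ways of raising all marks by one and adding a cell marked $1$.

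\smallskip
(C) \cite[Section 4]{CM}. Consider a word in $d_+,d_-,\varphi$ that maps $V_0$ to $V_0$. Read it from right to left, keeping a queue. The letter $d_+$ appends a new item, and $d_-$ removes the oldest item. The letter $\varphi$ removes the oldest item $v$, then appends a new item $u$, and imposes $p(u)<p(v)$. An item \emph{attacks} those that are in the queue when it is appended. Then the word sends $1$ to
\[
\sum_pq^{\#\{(u,v)\,:\,u\text{ attacks }v,\ p(u)<p(v)\}}\prod_uz_{p(u)},
\]
summed over the labellings $p$ that satisfy the imposed inequalities.

\smallskip
We grade $V_c$ by $|\mu|$ and allow formal sums of homogeneous elements. The operators $d_+$ and $\varphi$ have degree $1$, and $d_-$ has degree $0$. Let $B$ be the sum of the weights of all cells, and $B^\circ$ that of the unmarked cells. A plethystic expression $O(\xi_1,\dots,\xi_c;B^\circ)$ defines a diagonal operator on $V_c$. By (B),
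\begin{equation}\label{passminus}
O\,d_-=d_-\,O(\xi_1,\dots,\xi_c;B^\circ+\xi_{c+1}).
\end{equation}
If $O=O(\xi_2,\dots,\xi_c;B^\circ)$ does not involve $\xi_1$, then also
\begin{equation}\label{passplus}
O\,d_+=d_+\,O(\xi_1,\dots,\xi_{c-1};B^\circ),\qquad
O\,\varphi=\varphi\,O(\xi_1,\dots,\xi_{c-1};B^\circ+\xi_c).
\end{equation}

\begin{lemma}\label{onestrand}
We have $\partial_f(e_n)=d_-\,\xi_1^{-1}\big(f[B]-f[B^\circ]\big)\,\varphi^{n-1}d_+1$.
\end{lemma}

\begin{proof}
Let $E_n=d_+e_{n-1}[\z/M]$ and $E=\sum_{n\ge1}E_n$. By (A),
\[
E=\sum_je_j[\z/M]\cdot\prod_{i\ge0}(1+t^iu_1)^{-1}\qquad\text{and}\qquad\xi_1E=(1+u_1)E.
\]
Thus $(1-\xi_1)E_n=\varphi E_{n-1}$ for $n\ge2$. Let $\Pi$ be the diagonal operator on $V_1$ with eigenvalues $\Pi_\mu$. By (B), $\Pi\varphi=(1-\xi_1)\varphi\Pi$, and $1-\xi_1$ is invertible in degrees $n\ge2$. It follows that $\Pi E_n=\varphi^{n-1}d_+1$.

Normalize the basis $H_{\mu,\nu}$ of $V_1$, in which $\mu/\nu$ is marked, by $d_-H_{\mu,\nu}=H_\mu$. As $d_-d_+=e_1$, we have $d_+H_\nu=\sum_\mu d_{\mu\nu}H_{\mu,\nu}$. By \eqref{cauchy} and \eqref{pieri},
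\[
\varphi^{n-1}d_+1=\sum_{\mu\vdash n}\sum_\nu\frac{M\Pi_\mu c_{\mu\nu}}{w_\mu}H_{\mu,\nu}.
\]
Compare with \eqref{en} and \eqref{partial}.
\end{proof}

\subsection*{Passing one site}
Let $G_c=\prod_{i=1}^c(1+u_i)^{-1}$, which is fixed by the $T_i$. Note that $G_1=\sum_{n\ge1}\varphi^{n-1}d_+1$. By (A),
\[
\varphi G_c=-q^{c-1}u_1G_c,\qquad d_+G_c=(1+q^cu_1)G_{c+1},\qquad\xi_1d_+G_c=q^c(1+u_1)G_{c+1}.
\]
Therefore
\begin{equation}\label{states}
G_c=\varphi G_c+d_+G_{c-1}\quad(c\ge1),\qquad \xi_1d_+G_c=d_+G_c+(q^c-1)G_{c+1}\quad(c\ge0).
\end{equation}

\begin{lemma}\label{site}
We have $\displaystyle\Omega[xB]\,G_c=\sum_{j\ge0}W_{c,j}(x)\,\Omega[txB^\circ]\,d_-^{\,j}G_{c+j}$.
\end{lemma}

\begin{proof}
Let $R=\Omega[x(B-tB^\circ)]$ and $A_c=RG_c$. We must show that $A_c=\sum_jW_{c,j}d_-^jG_{c+j}$. From \eqref{passplus} we get
\[
(1-x\xi_1)Rd_+=d_+R,\qquad(1-x\xi_1)R\varphi=\varphi(1-tx\xi_c)R.
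\]
With \eqref{cross}, these give $R\varphi=\varphi R+(x/q)\,d_-\xi_1Rd_+$. Put $Z_c=Rd_+G_c$. Then $(1-x\xi_1)Z_c=d_+A_c$, and $\xi_1Z_c=Z_c+(q^c-1)A_{c+1}$ by \eqref{states}. Hence
\[
(1-x)Z_c=d_+A_c+x(q^c-1)A_{c+1},\qquad(1-x)\xi_1Z_c=d_+A_c+(q^c-1)A_{c+1}.
\]
Applying $(1-x)R$ to the first identity in \eqref{states}, we obtain for $c\ge1$
\begin{equation}\label{rec}
(1-xq^{c-1})A_c=d_+A_{c-1}+(1-x)\varphi A_c+\frac xq\,d_-\big(d_+A_c+(q^c-1)A_{c+1}\big).
\end{equation}
Together with $A_0=1$, this determines all the $A_c$, by induction on the degree and on the power of $x$. It remains to check that the proposed sums satisfy \eqref{rec}.

Fix $c\ge1$, and put $\phi_j=d_-^j\varphi G_{c+j}$ and $\psi_j=d_-^jd_+G_{c+j-1}$, so that $d_-^jG_{c+j}=\phi_j+\psi_j$. Using (A) and $d_+d_-=d_-d_+-(q-1)\varphi$ repeatedly, we find
\begin{gather*}
\varphi d_-^jG_{c+j}=q^{-j}\phi_j,\qquad
d_+d_-^jG_{c+j-1}=\psi_j-q(1-q^{-j})\phi_{j-1},\\
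d_-d_+d_-^jG_{c+j}=\psi_{j+1}-q(1-q^{-j})\phi_j .
\end{gather*}
So the coefficients of $\psi_j$ and $\phi_j$ on the right of \eqref{rec} are respectively
\begin{gather*}
W_{c-1,j}+\tfrac xqW_{c,j-1}+\tfrac xq(q^c-1)W_{c+1,j-1},\\
(q^{-j}-q)W_{c-1,j+1}+(q^{-j}-x)W_{c,j}+\tfrac xq(q^c-1)W_{c+1,j-1}.
\end{gather*}
Both equal $(1-xq^{c-1})W_{c,j}$, since the definition of $W$ gives
\begin{gather*}
\tfrac xq(q^c-1)W_{c+1,j-1}=(1-q^{-j})W_{c,j},\qquad
(q^{-j}-q)W_{c-1,j+1}=x(1-q^{c-1})W_{c,j},\\
W_{c-1,j}+\tfrac xqW_{c,j-1}=(q^{-j}-xq^{c-1})W_{c,j}.\qedhere
\end{gather*}
\end{proof}

\subsection*{The sweep}
\begin{proof}[Proof of Proposition~\ref{shuffle}]
Let
\[
\Psi_s=\prod_{\ell\le s}\Omega[y_\ell B]\prod_{\ell>s}\Omega[y_\ell B^\circ]\;G_1 .
\]
On $V_1$ we have $\Omega[xB]-\Omega[xB^\circ]=x\xi_1\Omega[xB]$. Telescoping,
\[
\sum_{s>L'}y_s\Psi_s=\Omega[\y'B]\,\xi_1^{-1}\big(\Omega[\y''B]-\Omega[\y''B^\circ]\big)G_1 .
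\]
By Lemma~\ref{onestrand}, it suffices to show that the degree $n$ part of $y_sd_-\Psi_s$ is the right side of \eqref{sortA}.

We build the configurations in \eqref{sortA} by scanning sites and north steps in increasing order. Steps are ordered by rank, and a site $\sigma$ is placed just before the steps whose rank begins with $\sigma$. Each unfinished column has one \emph{pending} step. Initially the only pending step is $(1,1)$, of rank $(0,s,1,1)$, and the next site is $(0,1)$. There are two kinds of moves.
\begin{itemize}
\item At a step $(i,h)$, either the column ends, or $(i,h+1)$ becomes pending.
\item At a site $\sigma$, we start $j\ge0$ new columns, whose first steps become pending.
\end{itemize}
Just before $\sigma$ is scanned there are $c_\sigma$ pending steps, and they all precede the site $\sigma+1$. After any move, the newly pending steps come after the other pending steps and after the next $L$ sites. For steps whose ranks have the same first two entries, this is ensured by the entry $-m_i$.

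To a stage with pending steps $v_1<\dots<v_c$, attach the element
\[
\Psi=\prod_\sigma\Omega\Big[x_\sigma\Big(B^\circ+\sum_{a\,:\,v_a\text{ after }\sigma}\xi_a\Big)\Big]G_c ,
\]
where $\sigma$ runs over the next $L$ sites. Initially $\Psi=\Psi_s$, and $\Psi=1$ once $c=0$.

If the step $v_1$ is scanned next, the product does not involve $\xi_1$. By \eqref{states} and \eqref{passplus}, $\Psi=\varphi\Psi'+d_+\Psi''$. Here $\Psi'$ and $\Psi''$ belong to the stages in which the column continues and ends, respectively.

If a site $\sigma$ is scanned next, its factor is $\Omega[x_\sigma B]$. Since $tx_\sigma=x_{\sigma+1}$, Lemma~\ref{site} and \eqref{passminus} give $\Psi=\sum_jW_{c_\sigma,j}(x_\sigma)\,d_-^j\Psi^{(j)}$. Here $\Psi^{(j)}$ belongs to the stage with $j$ new columns.

In each degree this process ends. It expresses $d_-\Psi_s$ as a sum, over configurations without empty columns, of $\prod_\sigma W_{c_\sigma,k_\sigma}(x_\sigma)$ times a word applied to $1$. The word has a $d_-$ for the start of each column, a $d_+$ for its last step, and a $\varphi$ for each of its other steps. The queue in (C) is the list of pending steps. Thus labels are required to increase up each column, and $u$ attacks $v$ exactly when $\rho(u)<\rho(v)<\rho(u)+1$. So the word evaluates to $\sum_pq^{\inv}\prod_u z_{p(u)}$, as required.
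\end{proof}

\section{A bigraded module}
Fix $n\ge1$ and $k=k'+k''$, with $k'\geq 0$ and $k''\ge1$. For $\F_{k,n}$ itself one takes $k'=0$. Cohomology has rational coefficients.

Let $\m=(m_1,\dots,m_k)$ with $m_1=-1$ and $0\le m_2\le\dots\le m_k$. Let $E=\C[\zeta]^k$, with basis $\epsilon_1,\dots,\epsilon_k$. Call a $k\times k$ matrix $\theta$ over $\C[\zeta,\zeta^{-1}]$ \emph{bounded} if $\deg\theta_{ij}\le m_j-m_i$ for all $i,j$. In that case, $\theta_\infty$ denotes the matrix of the coefficients of $\zeta^{m_j-m_i}$, and $\theta_1$ the value at $\zeta=1$. Let $X$ be the variety of triples $(N,\theta,F')$ such that
\begin{itemize}
\item $N\subset E$ is a submodule of codimension $n$ containing $\zeta^nE$;
\item $\theta$ is bounded, $\theta N\subset E$, and $\epsilon_1$ is a cyclic vector for $\theta_1$;
\item $F'\subset\C^k$ is a $\theta_\infty$-stable subspace of dimension $k'$ that does not contain $\epsilon_1$.
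\end{itemize}
The group $\Gamma$ of bounded automorphisms of $E$ fixing $\epsilon_1$ acts on $X$, sending a triple to $(gN,g\theta g^{-1},g_\infty F')$. The matrix $(\epsilon_1,\theta\epsilon_1,\dots,\theta^{k-1}\epsilon_1)$ gives an equivariant map from $X$ to $GL_k(\C[\zeta]/(\zeta-1)^a)$, which contains $\Gamma$ as a closed subgroup for large $a$. Since $\Gamma$ is an extension of a product of general linear groups by a unipotent group, its principal bundles are Zariski locally trivial. Hence the action is free and $X/\Gamma$ is a variety. The same applies to the other quotients below.

Let $\lambda=(\lambda_1,\dots,\lambda_L)$ be a weak composition of $k$ whose first $L'$ parts add up to $k'$, and let $\mu$ be a weak composition of $n$. Define $X_{\lambda\mu}$ by adding to a point of $X$
\begin{itemize}
\item a $\theta_\infty$-stable flag $0=F_0\subset\dots\subset F_L=\C^k$, with $\dim F_\ell/F_{\ell-1}=\lambda_\ell$ and $F_{L'}=F'$;
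\item a chain $E=N_0\supset N_1\supset\dots\supset N$, with $\zeta N_{j-1}\subset N_j$ and $\dim N_{j-1}/N_j=\mu_j$.
\end{itemize}
Write $\widetilde X_\m$ for the case where all the parts equal $1$.

On $X/\Gamma$, the vector bundles $F'$ and $\C^k/F'$ carry the endomorphism $\theta_\infty$, and $E/N$ carries the nilpotent endomorphism $\zeta$. Thus $X_{\lambda\mu}/\Gamma\to X/\Gamma$ is pulled back from two partial Grothendieck--Springer maps and one partial Springer map. We use the theorem of Borho and MacPherson \cite{BM} on their direct images, with proper base change. It says that $\Sy_{k'}\times\Sy_{k''}\times\Sy_n$ acts on $H_c^*(\widetilde X_\m/\Gamma)$, and that
\begin{equation}\label{springer}
H_c^{i}(X_{\lambda\mu}/\Gamma)\cong\mathrm{Hom}_{\Sy_\lambda\times\Sy_\mu}\big(\mathrm{triv}\otimes\mathrm{sign},\,H_c^{i+2\delta}(\widetilde X_\m/\Gamma)\big),\qquad\delta=\sum_j\binom{\mu_j}2 .
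\end{equation}

\begin{proposition}\label{module}
The odd cohomology $H_c^{2i+1}(\widetilde X_\m/\Gamma)$ vanishes, and
\[
\sum_{\m}\sum_{i\ge0}q^i\,t^{m_2+\dots+m_k}\,\Frob\,H_c^{2i+2k(n+1)}(\widetilde X_\m/\Gamma)
=\sum_{\kappa\vdash k',\ \nu\vdash k''}s_\kappa(\y')s_\nu(\y'')\;\omega\Delta_{s_\kappa}\partial_{s_\nu}(e_n(\z)).
\]
\end{proposition}

This proves Theorem~\ref{main}(d). We shall cut $X_{\lambda\mu}$ into pieces that match the terms of \eqref{sortB}. For a variety $Y$ without odd compactly supported cohomology, write $P(Y)=\sum_iq^i\dim H_c^{2i}(Y)$.

\subsection*{Strata indexed by configurations}
By the Bruhat decomposition, each $\Gamma$-orbit of flags contains exactly one flag $F_\ell=\langle\epsilon_i:\ell_i\le\ell\rangle$ for which the sites $\alpha_i=(m_i,\ell_i)$ increase weakly. The condition $\epsilon_1\notin F'$ means $\ell_1>L'$. Fix such a flag. Let $Y\subset X_{\lambda\mu}$ be the fibre over it, and $\Gamma_Y$ its stabilizer.

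Give the monomial $\zeta^h\epsilon_i$ the site $\alpha_i+h$ and the rank $\rho(i,h)$. The site of an element is the largest site of its monomials. A matrix $\theta$ is bounded with $\theta_\infty$ preserving the flag exactly when it does not raise sites. Let $\mon(\sigma)$ be the number of monomials of $E$ with site at most $\sigma$. Then $\dim\Gamma_Y=\sum_i\mon(\alpha_i)-1$, and the reductive quotient of $\Gamma_Y$ is $\prod_\sigma GL_{k_\sigma}$. Let $\T\subset\Gamma_Y$ be the diagonal torus, of rank $k-1$. The map $Y/\T\to Y/\Gamma_Y$ is the composite of an affine bundle of rank
\[
b=\sum_i\mon(\alpha_i)-\sum_\sigma\binom{k_\sigma}2-k
\]
and a product of full flag bundles. So if $Y/\T$ has no odd cohomology, neither has $Y/\Gamma_Y$, and
\begin{equation}\label{torus}
P(Y/\T)=q^b\prod_\sigma[k_\sigma]!\cdot P(Y/\Gamma_Y).
\end{equation}

We now stratify the chains by their leading monomials for the rank order. Suppose that $N_{j-1}$ has reduced Gr\"obner basis $v_1,\dots,v_k$, with leading monomials $\zeta^{s_i}\epsilon_i$. Choosing $N_j$ means choosing a subspace of codimension $\mu_j$ in $N_{j-1}/\zeta N_{j-1}=\langle v_1,\dots,v_k\rangle$. The Schubert cells of this Grassmannian are indexed by the set $I$ of the $\mu_j$ indices for which $s_i$ increases by one. Their dimensions are
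\begin{equation}\label{schubert}
\#\{(i,i'):i\in I,\ 1\le i'\le k,\ \rho(i',s_{i'})>\rho(i,s_i)\}-\binom{\mu_j}2 .
\end{equation}
Let $r_i$ be the final value of $s_i$, and let $p(i,h)$ be the stage $j$ at which $s_i$ reaches $h$. This gives a configuration $C$ with $\y^C\z^C=\y^\lambda\z^\mu$. The chains giving $C$ form a $\T$-stable affine cell. Let $S_C\subset Y$ be the preimage of this cell.

From now on, $v_1,\dots,v_k$ is the Gr\"obner basis of $N$. The conditions on $\theta$, apart from cyclicity, say that each $\theta v_i$ is an element of $E$ with site at most $\beta_i$. Thus $S_C$ is open in a vector bundle of rank $\sum_i\mon(\beta_i)$ over the cell.

\begin{lemma}\label{dimension}
If $S_C$ is nonempty, then
\[
\dim S_C-b-\sum_{i\ge2}c_i=k(n+1)-\delta+\inv(C)+\tie(C).
\]
\end{lemma}

\begin{proof}
Take a north step $u=(i,h)$ and an index $i'\ne i$. Let $h'$ be the integer with $\rho(u)-1<\rho(i',h')<\rho(u)$. The pair $(i,i')$ is counted in \eqref{schubert} at stage $p(u)$ exactly when $s_{i'}\ge h'$. This means that either $h'\le0$, or $v=(i',h')$ is a north step with $p(v)<p(u)$. The second case occurs $\inv(C)$ times in all.

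On the other hand,
\[
\mon(\alpha_i+h)-\mon(\alpha_i+h-1)=\#\{i':\alpha_{i'}\le\alpha_i+h\}=1+\#\{i'\ne i:h'\ge0\}.
\]
Summing over $u$, we get
\[
\dim S_C-\sum_i\mon(\alpha_i)=kn-\delta+\inv(C)+\#\{(u,i'):h'=0\}.
\]
The last term counts the pairs $i<i'$ with $r_i>0$ and $\alpha_{i'}\le\beta_i$. It therefore equals $\sum c_i-\sum\binom{k_\sigma}2+\tie(C)$.
\end{proof}

\subsection*{Cohomology of a stratum}
The next proof uses a version in families of the classical fact that spaces of coprime polynomials are rational homology spheres (compare \cite{Segal}).

\begin{lemma}\label{stratum}
If some $c_i=0$, then $S_C$ is empty. Otherwise $H^*(S_C/\T)$ lies in even degrees, with Poincar\'e polynomial $[c_2]\cdots[c_k]$, where $q$ marks degree two.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_k$ be the coordinate forms on $\C^k$, and let $D_i=\langle x_i,\dots,x_k\rangle$. The vector $\epsilon_1$ is cyclic exactly when $\theta_1$ has no left eigenvector in $D_2$. Over a given chain, the rows of $\theta$ are chosen independently. Row $i$ of $\theta_1$ is a linear function of row $i$ of $\theta$, and ranges over
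\[
U_i=\{w: w(v_j(1))=0\text{ whenever }\beta_j<\alpha_i\}.
\]
The $v_j(1)$ form a basis of $\C^k$, so $\dim U_i=k-i+1+c_i$. Also $U_i$ contains $D_i$ and $U_{i+1}$. If $c_i=0$, then $D_i=U_i$ is stable under $\theta_1$, so $S_C$ is empty. Assume that all $c_i\ge1$.

For $2\le i\le k+1$, let $S_i$ be the variety of chains in the cell together with rows $i,\dots,k$ of $\theta$, such that there is no left eigenvector in $D_i$. These varieties are smooth, $S_{k+1}$ is the cell, and $S_C$ is a vector bundle over $S_2$.

\smallskip
\emph{Step 1. For $\pi:S_i\to S_{i+1}$, the sheaf $R^j\pi_*\Q$ is constant of rank one for $j=0$ and $j=2c_i-1$, and is zero otherwise.}

Put $c=c_i$. Let $\bar\pi:A\to S_{i+1}$ be the vector bundle of possible $i$th rows, and let $a$ be its rank. Write $w\in U_i$ for the value of a row at $\zeta=1$. Let $Z\subset A\times\C$ consist of the pairs (row, $\eta$) for which there is a left eigenvector in $D_i$ with eigenvalue $\eta$. This says
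\[
w\in\eta x_i+D_{i+1}(\theta_1-\eta).
\]
So $Z$ is an affine bundle of rank $a-c-1$ over $S_{i+1}\times\C$. The projection $\psi:Z\to A$ is finite, since $\eta$ is an eigenvalue of the lower right block of $\theta_1$. Its image is the complement of the open set $\iota:S_i\to A$. The Koszul complex
\begin{equation}\label{koszul}
0\to\iota_!\Q\to\Q\to\psi_*\Q\to\wedge^2\psi_*\Q\to\cdots
\end{equation}
is exact, as one sees on stalks.

We claim that $R\bar\pi_!\wedge^s\psi_*\Q=0$ for $s\ge2$. This may be checked over a point of $S_{i+1}$. There $\theta_1$ gives a map $D_{i+1}\to U_i$ without eigenvectors. By Kronecker's classification of pencils, we may identify
\[
U_i=\bigoplus_{j=0}^c\C[\eta]_{\le d_j},\qquad D_{i+1}=\bigoplus_{j=0}^c\C[\eta]_{<d_j},
\]
in such a way that this map is multiplication by $\eta$. The eigenvalues produced by $w$ are then the common roots of the $c+1$ components of $w-\eta x_i$. The $j$th component has a fixed coefficient of $\eta^{d_j+1}$, and its lower coefficients are free. Hence the variety of rows with $s$ distinct ordered common roots is empty, or is an affine bundle over the space of $s$ distinct ordered points of $\C$.

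The stalk in question is the sign component of $H_c^*$ of this variety, because points fixed by a transposition do not affect a sign component. For the same reason, it is either zero or a shift of the sign component of $H_c^*(\C^s)$, which is zero too. This proves the claim.

By \eqref{koszul}, $R\pi_!\Q$ has just two nonzero cohomology sheaves. They are constant of rank one, in degrees $2a$ and $2a-2c+1$. Verdier duality completes Step 1.

\smallskip
\emph{Step 2.} The torus $\T$ is connected, so Step 1 yields an equivariant Gysin sequence
\[
\cdots\to H_\T^{j-2c_i}(S_{i+1})\xrightarrow{\ \chi_i\ }H_\T^j(S_{i+1})\to H_\T^j(S_i)\to\cdots,
\]
where the first map is multiplication by a class $\chi_i$. The ring $H_\T^*(S_{k+1})$ is a polynomial ring $\mathcal R$ in $k-1$ variables. Suppose inductively that $H_\T^*(S_{i+1})=\mathcal R/(\chi_k,\dots,\chi_{i+1})$ is a complete intersection of dimension $i-1$.

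The subtorus scaling $\epsilon_i,\dots,\epsilon_k$ acts freely on $S_i$. Indeed, suppose that one of its elements $g$ fixes a point and has an entry $\gamma\neq1$. Then $\langle x_j:g_j=\gamma\rangle\subset D_i$ is stable under $\theta_1$, and contains an eigenvector. Thus all stabilizers in $\T$ have dimension at most $i-2$. By the localization theorem \cite{Quillen}, the $\mathcal R$-module $H_\T^*(S_i)$ has dimension at most $i-2$. So does its submodule $H_\T^*(S_{i+1})/(\chi_i)$.

A homogeneous element of positive degree that lowers the dimension of a graded Cohen--Macaulay ring is not a zero divisor. Hence $H_\T^*(S_i)=H_\T^*(S_{i+1})/(\chi_i)$, and the induction continues. Finally, $H^*(S_C/\T)=H_\T^*(S_2)$ is the quotient of $\mathcal R$ by a regular sequence of degrees $2c_k,\dots,2c_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{module}]
By Lemma~\ref{stratum} and Poincar\'e duality,
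\[
P(S_C/\T)=q^{\dim S_C-\sum c_i}\,[c_2]\cdots[c_k].
\]
No stratum has odd cohomology, so these polynomials add over the cells, and then over the orbits of flags. By \eqref{torus} and Lemma~\ref{dimension}, $X_{\lambda\mu}/\Gamma$ has no odd cohomology, and
\[
P(X_{\lambda\mu}/\Gamma)=q^{k(n+1)-\delta}\sum_Cq^{\inv+\tie}\,\frac{[c_2]\cdots[c_k]}{\prod_\sigma[k_\sigma]!}.
\]
Here $C$ runs over the configurations with the given $\m$, with $\ell_1>L'$, and with monomial $\y^\lambda\z^\mu$. By \eqref{springer}, this sum over $C$ is the coefficient of $\y^\lambda\z^\mu$ in
\[
\omega_\z\sum_{i\geq 0}q^i\,\Frob\,H_c^{2i+2k(n+1)}(\widetilde X_\m/\Gamma).
\]
Multiply by $t^{m_2+\dots+m_k}$ and sum over $\m$. By \eqref{sortB} we obtain the corresponding coefficient of $\sum_{s>L'}\D_{k,n}^{(s)}$, and Proposition~\ref{shuffle} concludes the proof.
\end{proof}

\section{Future considerations}
Neither symmetry in Theorem~\ref{main}(b) is visible in the definition of dinv, and we have no bijective proof of them. The module of Proposition~\ref{module} is a cohomology space, and we do not know a presentation of it by polynomials in the manner of the diagonal harmonics. Finally, we have not proved the comparison between $\Delta_{h_{rn-1}}(e_n)$ and $q^{\binom{n-1}2}\nabla^r(e_n)$ suggested in \cite{ABG}.

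\end{document}
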